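\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\oPer}{\overline{\operatorname{Per}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title[Curvature Flow with Periodic Surface Tension]{On the Homogenization of Curvature Flow with Periodic Surface Tension in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gradient flow of a periodically weighted perimeter in the plane under parabolic scaling. To every smooth medium we associate an anisotropic curvature flow satisfying an Einstein relation: its coefficient is the stiffness of the homogenized surface tension divided by an explicit mobility coefficient. We prove that convex fronts never move faster than this law. They obey it exactly outside an exceptional set of directions, where the reciprocal of the gradient of the cell solution lies in $L^1$ but not in $L^3$. Homogenization follows for all initial data when this set is null, and in general the error is controlled by its size. We do not know whether it is always null. As applications, we show that a single closed geodesic in the plane pins every front, that Liouville media homogenize to a nontrivial flow, and that curvature flow is stable under smooth periodic perturbations, uniformly as the period tends to zero.
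\end{abstract}

\maketitle

\section{Introduction}

Let $a,m\in C^\infty(\T^2)$ be positive. Our subject is the limit as $\ep\to0^+$ of the viscosity solutions of
\begin{equation}\label{E:main}
\left\{\begin{array}{rl}
m(\ep^{-1}x)u^\ep_t-|Du^\ep|\Div\big(a(\ep^{-1}x)\widehat{Du^\ep}\big)=0&\text{in }\R^2\times(0,\infty),\\
u^\ep=u_0&\text{on }\R^2\times\{0\}.
\end{array}\right.
\end{equation}
The level sets follow the gradient flow of the perimeter with weight $a(\ep^{-1}x)$. Their inward normal velocity $V$ satisfies $mV=a\kappa+\ep^{-1}\langle Da,\nu\rangle$, where $\nu$ is the outward normal. When $m=a^2$, this is curve shortening in a periodic Riemannian metric.

Morfe \cite{Mo1} homogenized level set equations of this order in nondivergence form, and singled out the divergence form problem as open. The difficulty comes from the term of size $\ep^{-1}$. Lines are no longer stationary, and their role is taken by the minimal geodesics of the metric $a|dy|$. In some directions these foliate the plane, and in others they leave gaps. The two kinds of direction can alternate at every scale.

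Following Spohn \cite{Sp}, one expects a limiting law
\begin{equation}\label{E:einstein}
\overline m(\theta)V=(\bar\varphi+\bar\varphi'')(\theta)\,\kappa,
\end{equation}
where $\bar\varphi$ is the homogenized surface tension and $\theta$ is the normal direction. Here $\bar\varphi''$ is only a measure, and $\overline m$ may be infinite on a dense open set. We give a formula for $\overline m$ and show that \eqref{E:einstein} defines a level set flow. We then prove that \eqref{E:einstein} is the correct law, except possibly on an explicit set of directions $\cE$. We make no assumption of laminarity, closeness to a constant medium, or smoothness of correctors.

We have not proved that $\cE$ is always null, so homogenization for \emph{every} smooth medium remains open. It is reduced here to an integrability question about foliations by geodesics.

\subsection{Literature review}
The static problem is well understood. We refer to Bangert \cite{Ba1,Ba2} for minimal geodesics and the stable norm, and to \cite{Am,CT,CGN} for the cell problem.

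Barles and Souganidis \cite{BS} obtained an effective curvature flow for periodic reaction-diffusion equations, assuming a smooth family of pulsating waves. The closest unconditional results concern graphs in laminar media. These are due to Barles, Cesaroni, and Novaga \cite{BCN} for sharp interfaces and to Morfe \cite{Mo2} for diffuse ones, and the latter paper proves an Einstein relation. See \cite{CDN} for a related semilinear equation.

Beyond the laminar case, the results we know for \eqref{E:main} are examples of pinning. Building on Novaga and Valdinoci \cite{NV}, Feldman and Morfe \cite{FM} constructed smooth weights, uniformly close to $1$, for which $u^\ep\to u_0$. The hyperbolic scaling, in which the limit is of first order, is a different problem; see \cite{CM,FI}.

Several of our tools are borrowed. Mean convex flows are calibrated by their arrival time as in Huisken and Ilmanen \cite{HI}. Bounding the velocity and the slope separately is in the spirit of Sandier and Serfaty \cite{SS}. Proposition \ref{P:regularity} is inspired by Herman's use of the Schwarzian derivative to estimate invariant curves \cite{He} (see also \cite{KO}), and Lemma \ref{L:tube} contains Denjoy's distortion argument. Wulff shapes serve as test functions in Giga and Giga \cite{GG}, and a general theory of level set flows with nonsmooth anisotropy is given in \cite{CMNP}.

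\subsection{Organization of the Paper}
Section \ref{S:results} states the results, and Section \ref{S:examples} applies them. The cell problem is analyzed in Section \ref{S:cell}. Section \ref{S:upper} bounds the speed of convex fronts from above, and Sections \ref{S:foliations} and \ref{S:lower} bound it from below. Section \ref{S:comparison} passes from convex fronts to general initial data.

\subsection{Notation}
We write $\hat p=p/|p|$ and identify an angle $\theta$ with $e(\theta)=(-\sin\theta,\cos\theta)$. For $U\in BV_{\rm loc}$, $\nabla U$ is the density of the absolutely continuous part of $DU$. A convex body is a compact convex set with interior. Jordan domains \emph{converge} to a convex body if their boundaries, suitably parametrized, converge uniformly to its boundary traversed once. Geodesics are those of $a|dy|$ in $\R^2$.

\section{Main Results}\label{S:results}

\subsection{The Effective Coefficients}
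The homogenized surface tension is
\[
\bar\varphi(p)=\min\Big\{\int_{\T^2}a\,|DU|\ \Big|\ U-\langle p,\cdot\rangle\in BV(\T^2)\Big\}.
\]
We call the minimizers \emph{cell solutions}. The stiffness $\sigma=\bar\varphi+\bar\varphi''$ is a nonnegative measure on $S^1$, and $\sigma_{ac}$ denotes the density of its absolutely continuous part. For $e\in S^1$, set
\[
\overline m(e)=\min\Big\{\int_{\T^2}\frac{m}{|\nabla U|}\,dy\ \Big|\ U\text{ is a cell solution for }e\Big\}\in(0,\infty],\qquad \bar A=\frac{\sigma_{ac}}{\overline m}.
\]
All of these are even. If $a\equiv1$, then $\overline m=\int m$, in agreement with \cite{Mo1}.

\begin{prop}\label{P:cell}
(i) As measures, $\overline m^{-1}\sigma=\bar A\,d\theta$, and $\bar A\le\max(a/m)$ almost everywhere.

(ii) If $e$ is irrational and $\overline m(e)<\infty$, then the cell solution $U_e$ is unique up to a constant and belongs to $C\cap W^{1,1}_{\rm loc}$. Its level sets form a periodic Lipschitz foliation of $\R^2$ by minimal geodesics.
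\end{prop}

The effective equation is
\begin{equation}\label{E:effective}
\bar u_t-A(\widehat{D\bar u})\operatorname{tr}\big((\mathrm{Id}-\widehat{D\bar u}\otimes\widehat{D\bar u})D^2\bar u\big)=0,\qquad \bar u(\cdot,0)=u_0,
\end{equation}
with $A=\bar A$. Since this coefficient is merely measurable, we solve the equation by approximation.

\begin{prop}\label{P:effective}
Let $A\in L^1(S^1)$ be even and nonnegative, and let $u_0\in UC(\R^2)$. If smooth, even, positive functions $A_n$ converge to $A$ in $L^1$, then the corresponding viscosity solutions of \eqref{E:effective} converge locally uniformly. The limit depends only on $A$ and $u_0$, is continuous with respect to $A\in L^1$, and equals $u_0$ if $A=0$.
\end{prop}

We call this limit the solution of \eqref{E:effective}.

\subsection{Homogenization}
The exceptional set is
\[
\cE=\Big\{e\in S^1\text{ irrational}\ \Big|\ \bar A(e)>0,\ \int_{\T^2}|\nabla U_e|^{-3}\,dy=\infty\Big\}.
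\]
For $e\in\cE$, the function $|\nabla U_e|^{-1}$ lies in $L^1\setminus L^3$. In particular, $\cE$ contains no direction without a foliation, and no direction with a smooth, nondegenerate cell solution.

\begin{theorem}\label{T:main}
Fix $\Lambda>0$, $u_0\in UC(\R^2)$, and a compact set $\mathcal Q\subseteq\R^2\times[0,\infty)$. There is a function $\varpi$ with $\varpi(0)=\varpi(0^+)=0$ such that the following holds for all positive $a,m\in C^\infty(\T^2)$ with $a\le\Lambda m$. If $u^\ep$ solves \eqref{E:main} and $\bar u$ solves \eqref{E:effective} with $A=\bar A$, then
\[
\limsup_{\ep\to0^+}\,\sup_{\mathcal Q}|u^\ep-\bar u|\le\varpi\Big(\int_\cE\bar A\,d\theta\Big).
\]
In particular, if $\cE$ has measure zero, then $u^\ep\to\bar u$ locally uniformly.
\end{theorem}

\subsection{Convex Fronts}
For convex fronts, we identify the motion direction by direction. Let $(K(t))_{0\le t<t_K}$ be a nonincreasing family of convex bodies, and put $K(t)=\emptyset$ for $t\ge t_K$. Its arrival time is $T(x)=\sup\{t\mid x\in K(t)\}$.

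We call the family a \emph{convex evolution} if $T$ is differentiable, with $DT\ne0$, almost everywhere in $\{x\in K(0)\mid T(x)<\infty\}$. Its \emph{swept area} $\pi$ is the image of Lebesgue measure on this set under $x\mapsto(\widehat{DT}(x),T(x))$. For smooth, uniformly convex curves, $\pi=(V/\kappa)\,d\theta\,dt$. Thus \eqref{E:einstein} reads $\pi=\bar A\,d\theta\,dt$.

\begin{theorem}\label{T:convex}
Let $a,m\in C^\infty(\T^2)$ be positive and let $K_0$ be a convex body. There are nonincreasing families of Jordan domains $E^\ep(t)$, whose boundaries are smooth for $t>0$ and move by \eqref{E:main}, with the following property. Every sequence $\ep\to0^+$ has a subsequence along which $E^\ep(t)\to K(t)$ for all $t<t_K$, where $K$ is a convex evolution, $K(0)=K_0$, and
\begin{equation}\label{E:bounds}
\mathbf 1_{S^1\setminus\cE}\,\bar A\,d\theta\,dt\ \le\ \pi\ \le\ \bar A\,d\theta\,dt\qquad\text{on }S^1\times(0,t_K).
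\end{equation}
\end{theorem}

\subsection{Strategy of Proof}
Asymptotic expansions are not available, since the directions that carry a cell solution with nonvanishing gradient may form a Cantor set. The upper bound in \eqref{E:bounds} is variational. Near a point with normal $e$, the arrival time resembles a cell solution divided by $V$. The front therefore dissipates at least $\overline m(e)V$ per unit area swept.

For the lower bound, we use the foliations to measure how far the tangent of the front has turned. We select pairs of foliations whose directions differ by about $\ep^{2/3}$. A convex front turns from one to the other along an arc of about $\ep^{-1/3}$ periods. The force required for this turn is given by an exact identity, whose error term is negligible if the foliations have two integrable derivatives. We obtain these derivatives from the bound $|\nabla U_e|^{-1}\in L^3$. This is the only step at which the exponent $3$ is needed.

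Finally, Theorem \ref{T:convex} determines the motion of a self-similar shape, and a comparison argument shows that this shape determines the whole flow.

\section{Examples}\label{S:examples}

\subsection{Pinned Media}
Feldman and Morfe \cite{FM} observed that a front may leave small stationary bubbles behind, and raised the possibility that its bulk still moves. In the plane, a bubble bounded by a geodesic rules this out.

\begin{prop}
Suppose that the directions carrying a periodic foliation by minimal geodesics form a null set. Then $u^\ep\to u_0$ locally uniformly for every $u_0\in UC(\R^2)$. This applies whenever $a|dy|$ has a closed geodesic in $\R^2$.
\end{prop}

\begin{proof}
By Proposition \ref{P:cell}, $\bar A=0$ almost everywhere, so Theorem \ref{T:main} applies. A closed geodesic would be tangent to some leaf of any such foliation, and would then coincide with that leaf. This is impossible.
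\end{proof}

\subsection{Nearly Flat Media}
We first bound the stiffness from below.

\begin{lemma}\label{L:smooth}
For almost every $e$ that has a smooth cell solution $U$ with $\nabla U\ne0$, we have $\sigma_{ac}(e)\ge\big(\int_{\T^2}a^{-1}|\nabla U|^3\big)^{-1}$.
\end{lemma}

\begin{proof}
We may assume that $e$ is Diophantine and that $\bar\varphi$ is twice differentiable at $e$. The field $z=a\widehat{\nabla U}$ is divergence free. The level curves of $U$ are smoothly equivalent to a Diophantine linear foliation. Hence there is a smooth $v$, with periodic gradient, such that $2\langle z,\nabla^\perp v\rangle=-|\nabla U|^2$.

The field $z_t=z+t\nabla^\perp U+t^2\nabla^\perp v$ is divergence free, and $|z_t|\le a+O(|t|^3)$. Therefore $\bar\varphi(e')\ge\langle\int z_t,e'\rangle-O(|t|^3)$ for all $e'\in S^1$, with equality when $t=0$ and $e'=e$. Writing $c=\int a^{-1}|\nabla U|^3$, we have
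\[
\Big\langle e,\int\nabla^\perp v\Big\rangle=\int\langle\nabla U,\nabla^\perp v\rangle=-\frac c2 .
\]
Take $e'=\cos\vartheta\,e+\sin\vartheta\,e^\perp$ and $t=\vartheta/c$. Then $\bar\varphi(e')\ge\langle\int z,e'\rangle+\vartheta^2/(2c)-O(|\vartheta|^3)$, which proves the claim.
\end{proof}

The next result contrasts with the pinned media of \cite{FM}, which are close to $1$ in the uniform norm.

\begin{prop}
Fix $m$ and let $a_n\to1$ in $C^\infty(\T^2)$. Let $u^{n,\ep}$ solve \eqref{E:main} with $a=a_n$, and let $u$ solve \eqref{E:effective} with the constant coefficient $A=(\int m)^{-1}$. Then, for every compact $\mathcal Q$,
\[
\lim_{n\to\infty}\limsup_{\ep\to0^+}\,\sup_{\mathcal Q}|u^{n,\ep}-u|=0.
\]
\end{prop}

\begin{proof}
Let $e$ be Diophantine. By the KAM theorem \cite{Ms,Po}, the cell solution $U_{n,e}$ is smooth for large $n$, and $\nabla U_{n,e}\to e$ uniformly. Thus $|\cE_n|\to0$ and $\overline m_n\to\int m$ almost everywhere.

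Lemma \ref{L:smooth} gives $\liminf_n\sigma_{n,ac}\ge1$ almost everywhere, while $\sigma_n(S^1)=\int\bar\varphi_n\,d\theta\to2\pi$. Hence $\sigma_{n,ac}\to1$ in $L^1$. The $\bar A_n$ are uniformly bounded, so $\bar A_n\to A$ in $L^1$. Now apply Theorem \ref{T:main} and Proposition \ref{P:effective}.
\end{proof}

\subsection{Liouville Media}
Let $a^2=f_1(y_1)+f_2(y_2)$ and let $m$ be arbitrary. For $-\min f_1<c<\min f_2$, put $\phi_1=(f_1+c)^{-1/2}$ and $\phi_2=(f_2-c)^{-1/2}$. If $\nabla U=(\pm\phi_1,\pm\phi_2)$, then $a\widehat{\nabla U}=(\pm\phi_2^{-1},\pm\phi_1^{-1})$ is divergence free. So $U$ is a cell solution.

At each end of the range of $c$, one of the integrals $\int\phi_i$ diverges. These solutions therefore cover all directions off the axes, and $\cE$ is empty. Thus \eqref{E:main} homogenizes, and $\bar A>0$ almost everywhere by Lemma \ref{L:smooth}. This family includes all media laminated along a coordinate axis.

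\section{The Cell Problem}\label{S:cell}

We use the following known facts.
\begin{itemize}
\item[(F1)] For continuous positive $a$, the functionals $\int a(\ep^{-1}x)|Dv|$ $\Gamma$-converge to $\int\bar\varphi(Dv)$ on Lipschitz domains. The Wulff shape $\partial\bar\varphi(0)$ consists of the means of the periodic divergence free fields $z$ with $|z|\le a$. Almost every superlevel set of a cell solution is locally minimizing, with boundary in a strip \cite{Am,CT,CGN}.
\item[(F2)] The function $v\mapsto\bar\varphi(v^\perp)$ is the stable norm of $a|dy|$, and it is strictly convex. Distinct minimal geodesics with the same irrational direction are disjoint. Periodic foliations by minimal geodesics have uniformly Lipschitz tangent fields \cite{Ba1,Ba2,CGN,Ma}.
\end{itemize}

For positive $g\in C(\T^2)$, let $\bar\varphi_{a-sg}$ be the surface tension of the weight $a-sg$. Define
\[
G_g(p)=\lim_{s\to0^+}s^{-1}\big(\bar\varphi(p)-\bar\varphi_{a-sg}(p)\big).
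\]

\begin{lemma}\label{L:dual}
For each $e\in S^1$, $\ \overline m(e)=\sup_g\big\{2\int_{\T^2}\sqrt{mg}-G_g(e)\big\}$.
\end{lemma}

\begin{proof}
The difference quotient is at least $\int g|DU|$ for every cell solution $U$. It is at most $\int g|DU_s|$, where $U_s$ is a minimizer for $a-sg$. Along a subsequence, $U_s$ converges strictly, modulo constants, to a cell solution. Hence $G_g(e)=\max_U\int g|DU|$.

If $U$ and $U'$ are cell solutions, then $|D(U+U')|=|DU|+|DU'|$. So the measures $|DU|$ form a convex, weak-$*$ compact set. By the minimax theorem, the supremum in the statement equals
\[
\min_U\sup_g\Big\{2\int\sqrt{mg}-\int g|DU|\Big\}=\min_U\int\frac m{|\nabla U|}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cell}]
(i) Suppose $\overline m(e)<\infty$ and let $U$ attain it. Put $\xi=\int a\widehat{\nabla U}$ and $R=\int a/|\nabla U|$, so that $R\le\max(a/m)\,\overline m(e)$. Let $\xi'=\int z'$ be a point of the Wulff shape, with $z'$ as in (F1). Mollifying $z'$ to treat the singular part of $DU$, we find
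\[
\bar\varphi(e)-\langle\xi',e\rangle\ge\int\big(a|\nabla U|-\langle z',\nabla U\rangle\big)\ge\int\frac{|\nabla U|}{2a}\,|a\widehat{\nabla U}-z'|^2\ge\frac{|\xi-\xi'|^2}{2R}.
\]
Choosing $\xi'\in\partial\bar\varphi(e)$ shows that $\partial\bar\varphi(e)=\{\xi\}$. The inequality then says that the Wulff shape lies in the disc of radius $R$ centered at $\xi-Re$. Thus $\sigma$ has finite upper density at $e$, and its density is at most $R$ if it exists. The singular part of $\sigma$ is carried by the points of infinite density, so (i) follows.

(ii) Since $\nabla U\ne0$ almost everywhere, the minimal geodesics bounding the superlevel sets of $U$ are dense. By (F2), they and their limits form a periodic Lipschitz foliation. If $n$ is its unit normal, then $z=an$ is divergence free.

The direction is irrational, so the foliation has a unique transverse invariant measure up to a factor. This measure is $|DU'|$ for a monotone first integral $U'$ with mean gradient $e$. Any cell solution $\tilde U$ satisfies
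\[
\int a|D\tilde U|\ge\Big\langle\int z,e\Big\rangle=\int a|DU'|.
\]
Equality must hold, so $D\tilde U=n|D\tilde U|$, and hence $D\tilde U=DU'$. The holonomy is bi-Lipschitz, so the absolutely continuous part of $|DU|$ is also invariant. It is nonzero, and therefore equals $|DU|$. In particular, the transverse measure has no atoms and $U$ is continuous.
\end{proof}

\section{Upper Bound on the Speed}\label{S:upper}

Let $\Per_\ep$ be the perimeter with weight $a(\ep^{-1}x)$. For a compact convex set $K$, write
\[
k_K(e)=\min_{x\in K}\langle x,e\rangle,\qquad \oPer(K)=-\int_{S^1}k_K\,d\sigma.
\]
The second quantity is the $\bar\varphi$-perimeter of $K$.

\subsection{Outward Minimizing Solutions}
Choose smooth convex bodies $K_0^\ep\supseteq K_0$ converging to $K_0$. Let $E^\ep(0)$ minimize $\Per_\ep$ among bounded sets containing $K_0^\ep$. This is a $C^{1,1}$ Jordan domain with nonnegative weighted curvature.

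By the theorems of Angenent \cite{An} and Oaks \cite{Oa}, the flow starting from its boundary is smooth and embedded for $t>0$. It either exists forever or shrinks to a point. By the maximum principle, the enclosed domains $E^\ep(t)$ are nonincreasing, and either $V\equiv0$ or $V>0$ for $t>0$.

On the swept region, let $\cM_\ep=m(\ep^{-1}x)V\,dx$. This measure is the divergence of $a(\ep^{-1}x)\nu$, and its mass is the total energy dissipated. For each bounded $F\supseteq E^\ep(t)$,
\begin{equation}\label{E:calibration}
\cM_\ep(F\setminus E^\ep(t))\le\Per_\ep(F)-\Per_\ep(E^\ep(t)).
\end{equation}
Indeed, the minimality of $E^\ep(0)$ and submodularity give $\Per_\ep(F\cap E^\ep(0))\le\Per_\ep(F)$, and we apply the divergence theorem in $(F\cap E^\ep(0))\setminus E^\ep(t)$.

\begin{lemma}\label{L:loops}
Let $\ep\to0^+$ and $t_\ep\ge0$, and suppose that the convex hulls of $E^\ep(t_\ep)$ converge to $K$. Then $\Per_\ep(E^\ep(t_\ep))\to\oPer(K)$. If $K$ has interior, then $E^\ep(t_\ep)\to K$.
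\end{lemma}

\begin{proof}
By (F2), any convex polygon is a limit of domains bounded by geodesic segments whose $\Per_\ep$ converges to its $\oPer$. Using polygons slightly larger than $K$ in \eqref{E:calibration}, we get $\limsup\Per_\ep(E^\ep(t_\ep))\le\oPer(K)$.

Along a subsequence, the boundaries converge to a loop $\gamma$ with convex hull $K$. The $\bar\varphi$-length of $\gamma$ is at most $\liminf\Per_\ep(E^\ep(t_\ep))$. By the Cauchy--Crofton formula, this length equals
\[
\tfrac14\int_{S^1}\operatorname{Var}\langle\gamma,e\rangle\,d\sigma(e)\ge\oPer(K).
\]
So equality holds throughout. Since $\sigma$ has full support, $\langle\gamma,e\rangle$ rises and falls only once for a dense set of $e$. If $K$ has interior, $\gamma$ therefore traverses $\partial K$ once.
\end{proof}

By Helly's theorem, we may pass to a subsequence along which the convex hulls converge to a set $K(t)$ for every $t$, and $\cM_\ep\rightharpoonup\cM$. Let $t_K$ be the supremum of the times at which $K(t)$ has interior. We have $K(0)\supseteq K_0$ and $\oPer(K(0))\le\oPer(K_0)$, so $K(0)=K_0$.

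The Cauchy--Schwarz inequality gives $|E^\ep(t)\setminus E^\ep(t')|\le C|t'-t|^{1/2}$. Hence each set $\{T=t\}$ with $t<\infty$ is null. Passing to the limit in \eqref{E:calibration}, we obtain, for $t<t_K$ and compact convex $F\supseteq K(t)$,
\begin{equation}\label{E:limit calibration}
\cM(F\setminus K(t))\le\oPer(F)-\oPer(K(t)).
\end{equation}

\subsection{Dissipation}

\begin{lemma}\label{L:dissipation}
The family $K$ is a convex evolution. Almost everywhere in $\{T<t_K\}\cap K_0$, the density of $\cM$ satisfies $\cM_{ac}\ge\overline m(\widehat{DT})/|DT|$.
\end{lemma}

\begin{proof}
Fix $t_*<t_K$. Truncate $T$ and the arrival times $T^\ep$ at $t_*$, and extend them by zero. Then $T^\ep\to T$ in $L^1$. By the coarea formula and Lemma \ref{L:loops}, $\int a(\ep^{-1}x)|DT^\ep|\to\int\bar\varphi(DT)$. In view of (F1), this convergence also holds in the sense of measures.

Now apply the $\Gamma$-liminf inequality to the weight $a-sg$. It shows that any weak limit of $g(\ep^{-1}x)|DT^\ep|$ is at most $s^{-1}(\bar\varphi-\bar\varphi_{a-sg})(DT)$.

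On the swept region, $V=|DT^\ep|^{-1}$, so $mV+c^2g|DT^\ep|\ge2c\sqrt{mg}$ for every $c>0$. Pass to the limit and take densities. Using countable dense families of $c$, $g$, and $s$, we find that, almost everywhere in $\{0<T<t_*\}$,
\[
\cM_{ac}\ge2c\int_{\T^2}\sqrt{mg}-c^2G_g(\nabla T)\qquad\text{for all }c,g.
\]
Since $\cM_{ac}$ is finite almost everywhere, $\nabla T\ne0$ almost everywhere. The choice $c=|\nabla T|^{-1}$ and Lemma \ref{L:dual} give the stated inequality.

Finally, let $x$ be a point of approximate differentiability with $\nabla T(x)\ne0$. As $r\to0^+$,
\begin{equation}\label{E:blowup}
r^{-1}\big(K(T(x)+r\vartheta)-x\big)\to\{y\mid\langle\nabla T(x),y\rangle\ge\vartheta\}
\end{equation}
locally in measure. These sets are convex, so the convergence is also local in the Hausdorff sense. Hence $T$ is differentiable at $x$.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{E:bounds}]
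Let $\phi\in C(S^1)$ be positive and let $0<t_1<t_2<t_K$. Define
\[
F_t=\{x\mid\langle x,e\rangle\ge k_{K(t)}(e)-r\phi(e)\text{ for all }e\in S^1\}.
\]
Then $\oPer(F_t)-\oPer(K(t))\le r\int\phi\,d\sigma$.

Let $x$ be a point as in \eqref{E:blowup}, and put $n=\widehat{DT}(x)$. Suppose that $0<\vartheta<\phi(n)|DT(x)|$ and $t=T(x)+r\vartheta$. For small $r$, \eqref{E:blowup} shows that $k_{K(t)}(e)-\langle x,e\rangle$ is negative for $e$ away from $n$, and is at most $r\vartheta/|DT(x)|+o(r)$ for all $e$. Thus $x\in F_t\setminus K(t)$. If $t_1<T(x)<t_2$, it follows that
\[
\liminf_{r\to0^+}\frac1r\int_{t_1}^{t_2}\mathbf 1_{F_t\setminus K(t)}(x)\,dt\ge\phi(n)|DT(x)|.
\]
Integrate \eqref{E:limit calibration} in time and use Fatou's lemma and Lemma \ref{L:dissipation}. This gives
\[
\int_{\{t_1<T<t_2\}}(\phi\,\overline m)(\widehat{DT})\,dx\le(t_2-t_1)\int\phi\,d\sigma.
\]
Hence $\overline m\,\pi\le\sigma\otimes dt$, and Proposition \ref{P:cell}(i) completes the proof.
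\end{proof}

\section{Regularity of the Foliations}\label{S:foliations}

In this section and the next, we work in the variable $y=x/\ep$.

\subsection{Coordinates}
Fix an irrational $\theta_0$ with $\overline m(\theta_0)<\infty$. After replacing $y$ by $-y$ if necessary, we may assume that $\cos\theta_0>0$.

Average the function $y_1$ over long segments of the leaves, and mollify. This produces a smooth function $s$, with $s-y_1$ periodic, whose derivative along the leaves is positive. It defines a fibration of $\T^2$ by circles. So we can complete it to smooth coordinates $(s,w)$ with $w-y_2$ periodic. Write $dy=\mathcal J\,ds\,dw$, and let a dot denote $d/ds$.

The weighted length of a graph $w(s)$ is a Lagrangian action. Let $H(s,w,p)$ be its Hamiltonian. On the compact range of momenta that we use, $H$ is smooth and $H_{pp}\ge c>0$. A graph moving by \eqref{E:main} with $\ep=1$, with upward normal velocity $V$, satisfies
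\begin{equation}\label{E:hamilton}
\dot w=H_p,\qquad\dot p=-H_w+F,\qquad F=\mathcal J\,mV.
\end{equation}

By (F2), tangent fields of foliations converge uniformly when their directions converge to an irrational foliated direction. So the foliations with $\theta$ near $\theta_0$ consist of graphs. Each is described by a uniformly Lipschitz momentum field $\psi(s,w)$. The calibration is the closed form $\psi\,dw-H\,ds$, so
\begin{equation}\label{E:HJ}
\psi_s+\partial_w[H(s,w,\psi)]=0.
\end{equation}

We label the foliations by $P=\int_0^1\psi\,dw$. The periods of the calibration show that $D\bar\varphi(e(\theta))=-(P,\alpha(P))$, where $\alpha(P)=\int_{\T^2}H(s,w,\psi_P)\,ds\,dw$. Extend $\alpha$ so that these points parametrize the upper boundary of the Wulff shape. Then $\alpha$ is convex, and
\begin{equation}\label{E:dP}
\omega(P):=\alpha'(P)=\tan\theta(P),\qquad dP=\cos\theta\,d\sigma.
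\end{equation}
Foliations with different directions are nowhere tangent. Hence $\psi_P$ is strictly increasing in $P$.

Let $\mathcal G$ be the set of those $P$ for which $\theta(P)$ is irrational, close to $\theta_0$, and $|\nabla U|^{-1}\in L^3$. For $P\in\mathcal G$, set $\beta=U/\cos\theta$ and $\rho_P=\beta_w$. Then $\rho_P\asymp|\nabla U|$, and $\rho_P\,ds\,dw$ is the unique invariant probability measure of $\dot w=H_p(\psi_P)$.

Let $\ell$ be Euclidean arclength, and let $\mu_P=m\mathcal J\,ds/d\ell$, evaluated along the leaves. The covector $dw-\dot w\,ds$ has norm $\mathcal J^{-1}d\ell/ds$. Therefore
\begin{equation}\label{E:mobility coordinates}
\int_{\T^2}\mu_P\,\rho_P^{-1}\,dy=\int_{\T^2}\frac m{|\nabla\beta|}\,dy=\overline m(\theta)\cos\theta.
\end{equation}

\subsection{Pairs of Foliations}
Given $P_1<P_2$ in $\mathcal G$, write $\psi_i=\psi_{P_i}$ and
\[
\delta=\psi_2-\psi_1,\qquad\rho=\frac\delta{P_2-P_1},\qquad v=\int_0^1H_p(s,w,\psi_1+t\delta)\,dt.
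\]
By \eqref{E:HJ}, $\rho_s+(\rho v)_w=0$. So there is a $C^{1,1}$ function $\zeta$ with $d\zeta=\rho\,(dw-v\,ds)$. The function $\zeta-w+\bar\omega s$ is periodic, where
\[
\bar\omega=\frac{\alpha(P_2)-\alpha(P_1)}{P_2-P_1}\in[\omega(P_1),\omega(P_2)].
\]
Along any graph whose momentum lies between $\psi_1$ and $\psi_2$, we have $\dot\zeta=\rho(H_p-v)$. Thus
\begin{equation}\label{E:drift}
|\dot\zeta|\le C(P_2-P_1)\rho^2.
\end{equation}
On the leaves of $P_1$, we also have $\dot\zeta\le-c(P_2-P_1)\rho^2$, and the mean of $\dot\zeta$ is $\omega(P_1)-\bar\omega$. Hence
\begin{equation}\label{E:twist}
\int_{\T^2}\rho^2\rho_{P_1}\,ds\,dw\le C\,\frac{\omega(P_2)-\omega(P_1)}{P_2-P_1}.
\end{equation}

When one of $P_1,P_2$ is fixed and the other tends to it, unique ergodicity shows that $\rho$ converges weakly to the invariant density. For continuous $\phi\ge0$, the monotone function $P\mapsto\int\phi\,\psi_P$ therefore has derivative $\int\phi\,\rho_P$ along $\mathcal G$. The integral of the derivative of a monotone function is at most its increment. So, for every compact $\cK\subseteq\mathcal G$,
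\begin{equation}\label{E:average}
\rho\ge\frac1{P_2-P_1}\int_{\cK\cap[P_1,P_2]}\rho_P\,dP\qquad\text{a.e.\ in }\T^2.
\end{equation}

\subsection{Two Integrable Derivatives}

\begin{prop}\label{P:regularity}
For almost every $P\in\mathcal G$, we have $\partial_w^2\psi_P\in L^1(\T^2)$.
\end{prop}

\begin{proof}
\textbf{Step 1: Integrability of $\rho_P$.}
By Lusin's theorem, almost every $P\in\mathcal G$ is a density point of a compact set on which $P\mapsto\rho_P\in L^1$ is continuous. We may also assume that $\omega$ is differentiable at $P$. Take $P_1=P$ and let $P_2\to P$ within this set. Since $\rho$ has mass one, \eqref{E:average} gives $\rho\to\rho_P$ in $L^1$. By \eqref{E:twist} and Fatou's lemma, $\rho_P\in L^3$.

Let $X(s,\cdot)$ be the inverse of $\beta(s,\cdot)$, so that the leaves are the graphs of $X(\cdot,\beta)$. Put $J=X_\beta=1/\rho_P$. Let $\langle\cdot\rangle$ denote the mean over $(s,\beta)\in[0,1]^2$. For functions on the torus, this mean annihilates $s$-derivatives and is invariant under shifts of $\beta$. We have
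\[
\langle J^4\rangle=\int\rho_P^{-3}<\infty,\qquad\langle J^{-2}\rangle=\int\rho_P^3<\infty.
\]

\textbf{Step 2: Three leaves.}
For small $r>0$, define
\[
b=X(s,\beta+r)-X(s,\beta),\qquad G=\frac{\psi(s,X(s,\beta+r))-\psi(s,X(s,\beta))}b.
\]
Let $b_-$ and $G_-$ be the same functions evaluated at $\beta-r$, and put $L=b+b_-$ and $Y=G-G_-$. The slopes $G$ and $G_-$ are bounded. We claim that
\begin{equation}\label{E:three leaves}
\langle L^2Y^2\rangle\le C\langle L^4\rangle.
\end{equation}

Evaluate the $(w,p)$-derivatives of $H$ on the middle leaf, and set
\[
\mathsf A(G)=H_{wp}+GH_{pp},\qquad\mathsf Q(G)=D^2H[(1,G)^{\otimes2}],\qquad\mathsf C(G)=D^3H[(1,G)^{\otimes3}].
\]
Taylor expansion of Hamilton's equations gives
\begin{align*}
\dot b/b&=\mathsf A(G)+O(L),&\dot G&=-\mathsf Q(G)-\tfrac12b\,\mathsf C(G)+O(L^2),\\
\dot b_-/b_-&=\mathsf A(G_-)+O(L),&\dot G_-&=-\mathsf Q(G_-)+\tfrac12b_-\mathsf C(G_-)+O(L^2).
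\end{align*}
Note that $\mathsf Q(G)-\mathsf Q(G_-)=(\mathsf A(G)+\mathsf A(G_-))Y$. Consequently, $Z=bb_-Y$ satisfies
\[
\dot Z=-\tfrac12bb_-L\big(\mathsf C(G)+O(|Y|+L)\big).
\]

We test this equation against
\[
f=\frac{b^3-b_-^3}{bb_-L}=2\sinh z-\tanh(z/2),\qquad z=\log(b/b_-).
\]
First,
\[
\dot Zf=-\tfrac12(b^3-b_-^3)\mathsf C(G)+O(L^3|Y|+L^4).
\]
Shifting $\beta$ by $r$ turns $b^3$ into $b_-^3$ and changes $\mathsf C(G)$ by $O(|Y|+L)$. Hence $|\langle\dot Zf\rangle|\le C\langle L^3|Y|+L^4\rangle$.

Second, $\dot z=H_{pp}Y+O(L)$ and $bb_-\,df/dz\asymp bb_-\cosh z\asymp L^2$. Hence
\[
Z\dot f\ge cL^2Y^2-CL^3|Y|.
\]
Since $\langle Z\dot f+\dot Zf\rangle=0$, Young's inequality gives \eqref{E:three leaves}.

\textbf{Step 3: Conclusion.}
By Jensen's inequality,
\[
\langle L^4\rangle\le Cr^4\langle J^4\rangle,\qquad(r/L)^2\le\fint_{\beta-r}^{\beta+r}J^{-2}.
\]
So $Y/r=(LY/r^2)(r/L)$ is the product of a family bounded in $L^2$ and a family with uniformly integrable squares. It is therefore uniformly integrable.

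As $r\to0^+$, $G\to\psi_w\circ X$ boundedly almost everywhere. Thus $Y/r\to\partial_\beta(\psi_w\circ X)$ in distributions, and this derivative belongs to $L^1$. Composing with the monotone, absolutely continuous function $\beta(s,\cdot)$ gives $\psi_{ww}\in L^1$.
\end{proof}

By Lusin's theorem, $\mathcal G$ is, up to a null set, a countable union of compact sets $\cK$ with the following properties:
\begin{itemize}
\item[(K1)] $|\omega(P')-\omega(P)|\le C|P'-P|$ for $P\in\cK$ and all nearby $P'$.
\item[(K2)] The map $P\mapsto(\rho_P,\rho_P^{-1},\partial_w^2\psi_P)$ is continuous from $\cK$ to $L^1(\T^2)^3$.
\end{itemize}

\section{Lower Bound on the Speed}\label{S:lower}

Fix such a set $\cK$ and small parameters $\eta,\gamma>0$. Put
\[
r=\ep^{1/3},\qquad q=\eta/r,\qquad\Delta=\eta r^2.
\]
Constants do not depend on $\eta$, $\gamma$, or $\ep$. Terms $o(1)$ vanish as $\ep\to0^+$ with $\eta$ and $\gamma$ fixed, uniformly in the pairs and curves considered.

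\subsection{Estimates Between Two Foliations}
We say that a pair $P_1<P_2$ in $\cK$ is \emph{admissible} if
\[
P_2-P_1\le\Delta,\qquad|\cK\cap[P_1,P_2]|\ge(1-o(1))\Delta,
\]
for a prescribed $o(1)$, and if some $P\in[P_1,P_2]$ satisfies
\begin{equation}\label{E:nonresonant}
\dist(k\omega(P),\Z)\ge4r\qquad\text{for all integers }1\le k\le q.
\end{equation}

\begin{lemma}\label{L:tube}
Let $g\in C(\T^2)$ be a fixed positive function. Let $(P_1,P_2)$ be admissible, with $\|\rho_{P_1}^{-1}-g\|_{L^1}\le\gamma$. Consider a $C^1$ graph, over an interval of length at most $q$, whose momentum lies between $\psi_1$ and $\psi_2$. If $\eta$ is small, then, along this graph,
\begin{equation}\label{E:tube estimates}
\int(|\delta_w|+\delta)\,ds\le C\eta+o(1),\qquad\int(\rho^{-1}-g)_+^2\,ds\le\frac{C\gamma+o(1)}r.
\end{equation}
\end{lemma}

\begin{proof}
By (K2), \eqref{E:average}, and Jensen's inequality, the following hold in $L^1(\T^2)$:
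\begin{equation}\label{E:norms}
\begin{gathered}
\|\rho-\rho_{P_1}\|+\|\delta_{ww}\|=o(1),\qquad\|\rho^{-1}\|+\|v_{ww}\|\le C,\\
\|(\rho^{-1}-g)_+\|\le\gamma+o(1).
\end{gathered}
\end{equation}
Let $I$ be an interval of length $q$ containing the domain of the graph. Normalize $\zeta$ to vanish at some point of the graph. Consider the tubes
\[
Q=\{s\in I,\ |\zeta|\le r\},\qquad Q'=\{s\in I,\ |\zeta|\le r/2\},
\]
with sections $Q_s$ and $Q'_s$. By (K1), $q|\bar\omega-\omega(P)|\le C\eta^2r$ for the $P$ in \eqref{E:nonresonant}. So $\dist(k\bar\omega,\Z)\ge3r$ for $1\le k\le q$, and $Q$ \emph{embeds} in $\T^2$. The norms in \eqref{E:norms} therefore control the corresponding integrals over $Q$.

\textbf{Step 1: Bounded distortion.}
On a section, $\partial_\zeta(\rho^2)=2\delta_w/(P_2-P_1)$. Thus $\rho^2$ differs from an affine function of $\zeta$ by at most
\[
\Xi(s)=\frac{Cr}\Delta\int_{Q_s}|\delta_{ww}|\,dw,\qquad\text{and}\qquad\int_I\Xi\,ds=o(q).
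\]
The area of $Q$ is $\iint\rho^{-1}d\zeta\,ds\le1$. Hence $\max_{Q_s}\rho\ge\eta$ for at least half of the $s\in I$. On some section, therefore, $\Xi=o(1)\max_{Q_s}\rho^2$.

A nonnegative affine function on $[-r,r]$ is at least a quarter of its maximum on $[-r/2,r/2]$. So $\max\rho^2\le5\min\rho^2$ on the half of this section that lies in $Q'$.

Along each curve $\{\zeta=\text{const}\}$, the derivative of $\log\rho$ is $-v_w$. So the difference between the values of $\log\rho$ on two such curves varies by at most $\int_Q|v_{ww}|\le C$. Writing $M(s)=\max_{Q'_s}\rho$, we conclude that
\begin{equation}\label{E:distortion}
\rho\ge cM(s)\quad\text{on }Q'_s,\qquad\text{for every }s\in I.
\end{equation}

\textbf{Step 2: Confinement.}
The tube $\{s\in I,\ |\zeta|\le r/4\}$ has $\rho$-measure $qr/2=\eta/2$. By \eqref{E:norms}, its section at some $s_*$ has $\rho_{P_1}$-measure at least $r/4$.

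Let $I'\subseteq I$ be an interval containing $s_*$ with $\int_{I'}M^2\le c_0r/\Delta$. If $c_0$ is small, \eqref{E:drift} shows that the leaves of $P_1$ through this section stay in $Q'$ over $I'$. By \eqref{E:distortion}, \eqref{E:twist}, and (K1),
\[
r\int_{I'}M^2\,ds\le C\int_{Q'}\rho^2\rho_{P_1}\le C.
\]
For small $\eta$, we have $C/r<c_0r/\Delta$. Enlarging $I'$ continuously, we deduce that
\begin{equation}\label{E:M}
\int_IM^2\,ds\le C/r.
\end{equation}
By \eqref{E:drift}, $|\zeta|\le C\Delta/r=C\eta r$ on the given graph. So the graph stays in $Q'$.

\textbf{Step 3: The first estimate.}
The mean value theorem gives a point of $Q'_s$ at which $|\partial_\zeta\rho^2|\le M^2/r$. On the graph, therefore,
\[
|\delta_w|\le\frac{\Delta M^2}r+\int_{Q_s}|\delta_{ww}|\,dw,\qquad\delta\le\Delta M.
\]
By \eqref{E:M}, the integral of the sum is at most $C\Delta/r^2+o(1)=C\eta+o(1)$.

\textbf{Step 4: The second estimate.}
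Let $\varrho(s)$ be the value of $\rho$ on the graph. Since $dw=\rho^{-1}d\zeta$, \eqref{E:distortion} gives
\begin{equation}\label{E:varrho}
\varrho(s)^{-2}\le\frac Cr\int_{Q'_s}\rho^{-1}\,dw,\qquad\text{and hence}\qquad\int\varrho^{-2}\,ds\le\frac Cr.
\end{equation}
Let $\lambda\to0^+$ sufficiently slowly with $\ep$. Let $B$ be the set of $s$ for which $\Xi(s)>\lambda\varrho(s)^2$ or $|Q_s|>\lambda$. Chebyshev's inequality, applied to $\Xi$, $\varrho^{-2}$, and $|Q_s|$, gives $|B|=o(q)$.

The part of $Q'$ over $B$ has $\rho$-measure $o(1)$. Since $\|\rho^{-1}\|\le C$, it also has area $o(1)$. So \eqref{E:varrho} and \eqref{E:norms} give $\int_B\varrho^{-2}\,ds\le(C\gamma+o(1))/r$.

Now let $s\notin B$. The affine approximation of $\rho^2$ is nonincreasing in one direction away from the graph. Hence $\rho^{-1}\ge(1-\lambda)\varrho^{-1}$ on a $\zeta$-interval of length $r/2$ in $Q_s$. Also, $g$ oscillates by $o(1)$ on $Q_s$. Thus
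\[
\int_{Q_s}(\rho^{-1}-g)_+\,dw\ge\int_{Q_s}(\rho^{-1}-g)_+^2\,d\zeta\ge\frac r2\big((1-\lambda)\varrho^{-1}-g-o(1)\big)_+^2.
\]
Integrating in $s$ and using \eqref{E:norms} and \eqref{E:varrho} completes the proof.
\end{proof}

\subsection{Turning of the Front}
Fix $0<t_1<t_2<t_K$. For $t\in(t_1,t_2)$, orient $\Gamma_t=\ep^{-1}\partial E^\ep(t)$ counterclockwise. Since a foliation exists, $\Gamma_t$ is not a geodesic, so $V>0$.

The tangent of $\Gamma_t$ makes one full turn relative to the tangent field of any foliation. Since $V>0$, it crosses that field and its opposite only counterclockwise. So it agrees with each of them exactly once. These two points are the minimum and maximum of the cell solution on $\Gamma_t$, and the cell solution is monotone on the two arcs between them.

For $P_1<P_2$, let $\Gamma_t(P_1,P_2)$ be the arc between the two minimum points. It is a graph whose momentum passes from $\psi_1$ to $\psi_2$. Disjoint intervals of $P$ give disjoint arcs.

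On this arc, set $\Theta=(p-\psi_1)/\delta$. By \eqref{E:hamilton} and \eqref{E:HJ}, the functions $z_i=p-\psi_i$ satisfy
\[
\dot z_i=F-B_iz_i,\qquad B_i=\int_0^1\big(H_{wp}+\psi_{i,w}H_{pp}\big)(s,w,\psi_i+tz_i)\,dt.
\]
The chain rule is justified because $\psi_i(s,\cdot)$ is $C^1$ for almost every $s$. It follows that
\[
\dot\Theta=F/\delta+\Theta(1-\Theta)(B_2-B_1),\qquad|B_2-B_1|\le C(|\delta_w|+\delta).
\]
As $\Theta$ goes from $0$ to $1$ along the arc, we obtain
\begin{equation}\label{E:turning}
P_2-P_1\le\int_{\Gamma_t(P_1,P_2)}\frac F\rho\,ds+C\Delta\int_{\Gamma_t(P_1,P_2)}(|\delta_w|+\delta)\,ds
\end{equation}
whenever $P_2-P_1\le\Delta$.

The next lemma locates these arcs on the macroscopic front. Given $I=[P_-,P_+]$ with endpoints in $\cK$, let $\Omega^\ep_I$ be the union of the arcs $\ep\Gamma_t(P_-,P_+)$ over $t\in(t_1,t_2)$.

\begin{lemma}\label{L:location}
Almost every $x$ that belongs to $\Omega_I^\ep$ for infinitely many $\ep$ of our sequence satisfies $\widehat{DT}(x)\in\theta(I)$ and $t_1\le T(x)\le t_2$.
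\end{lemma}

\begin{proof}
We may assume that $T$ is differentiable at $x$, with $DT(x)\ne0$. Suppose $x\in\partial E^\ep(t_\ep)$. Then $t_\ep\to T(x)$. By Lemma \ref{L:loops}, a subsequence of $E^\ep(t_\ep)$ converges to a convex body lying between $\{T>T(x)\}$ and $\{T\ge T(x)\}$. Its boundary has a tangent $\tau$ at $x$, with inward normal $\widehat{DT}(x)$.

On $\partial E^\ep(t_\ep)$, the point $x$ lies on the arc along which the rescaled cell solution of $P_-$ increases from its minimum to its maximum. It also lies on the arc along which that of $P_+$ decreases. These functions converge uniformly to $\langle e(\theta(P_\pm)),\cdot\rangle$. Hence
\[
\langle\tau,e(\theta(P_-))\rangle\ge0\ge\langle\tau,e(\theta(P_+))\rangle,
\]
which says that $\widehat{DT}(x)\in\theta(I)$.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{E:bounds}]
Cover $\cK$ by finitely many disjoint closed intervals $I_i$ with endpoints in $\cK$. Choose them so short that they have length at most $\gamma$, and that, on each $\cK\cap I_i$, the functions $\psi_P$ oscillate by at most $\gamma$ uniformly and the functions $\rho_P^{-1}$ lie within $\gamma$ in $L^1$ of a single continuous $g_i>0$. Let $\mu_i=\mu_P$ for some $P\in\cK\cap I_i$. By \eqref{E:mobility coordinates},
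\[
\int_{\T^2}\mu_ig_i\,dy\le M_\cK+C\gamma,\qquad M_\cK:=\max_\cK\,\overline m\cos\theta.
\]

Divide each $I_i$ into windows of length $\Delta$, discarding the remainder. By the Lebesgue density theorem, the windows that $\cK$ fills up to a fraction $o(1)$ cover all of $\cK$ but measure $o(1)$.

The slopes $\omega$ in a bounded range that violate \eqref{E:nonresonant} have measure at most $Cqr=C\eta$. By Proposition \ref{P:cell}(i) and \eqref{E:dP}, $dP\le C\,d\omega$ on $\cK$. So the extreme points of $\cK$ in the windows provide admissible pairs, spanning nonoverlapping intervals of total length at least $|\cK|-C\eta-o(1)$.

For each $t$, cut the corresponding arcs into pieces of $s$-length at most $q$. The curve $\Gamma_t$ has length at most $C/\ep=Cq/\Delta$. So there are at most $C/\Delta$ pieces in all. Now sum \eqref{E:turning} over the pairs, use $\rho^{-1}\le g_i+(\rho^{-1}-g_i)_+$, and apply Lemma \ref{L:tube}. Since $\Delta r=\eta\ep$, the result is
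\[
|\cK|-C\eta-o(1)\le\sum_i\int_{\Gamma_t(I_i)}Fg_i\,ds+\Big(\sum_i\int_{\Gamma_t(I_i)}F^2\,ds\Big)^{1/2}\Big(\frac{C\gamma+o(1)}{\eta\ep}\Big)^{1/2}.
\]

We integrate this over $(t_1,t_2)$, recalling that microscopic time is $t/\ep^2$. The energy identity gives $\iint F^2\,ds\,dt\le C\ep^2\cdot\ep^{-1}$. So the last term contributes at most $C(\gamma/\eta)^{1/2}+o(1)$.

On $\Gamma_t(I_i)$, we have $F\,ds=V\,m\mathcal J\frac{ds}{d\ell}\,d\ell\le(1+C\gamma)\mu_iV\,d\ell$, and $V\,d\ell$ is the rate at which area is swept. Therefore
\[
\int_{t_1}^{t_2}\!\int_{\Gamma_t(I_i)}Fg_i\,ds\,dt\le(1+C\gamma)\int_{\Omega^\ep_{I_i}}(\mu_ig_i)(\ep^{-1}x)\,dx.
\]
Let $\ep\to0^+$ and use Lemma \ref{L:location}. Since $\pi$ is absolutely continuous, we obtain
\[
(t_2-t_1)(|\cK|-C\eta)\le(M_\cK+C\gamma)\,\pi\Big(\bigcup_i\theta(I_i)\times(t_1,t_2)\Big)+C(\gamma/\eta)^{1/2}.
\]
Send $\gamma\to0^+$ and then $\eta\to0^+$. By \eqref{E:dP}, this gives
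\[
(t_2-t_1)\int_{\theta(\cK)}\cos\theta\,d\sigma\le M_\cK\,\pi\big(\theta(\cK)\times(t_1,t_2)\big).
\]

The same inequality holds for every compact subset of $\cK$, and $\overline m\cos\theta$ is continuous on $\cK$. Hence $\pi\ge\overline m^{-1}\sigma\otimes dt$ on $\theta(\mathcal G)\times(0,t_K)$. Countably many sets $\theta(\mathcal G)$ cover almost all of $\{\bar A>0\}\setminus\cE$. This completes the proof of Theorem \ref{T:convex}.
\end{proof}

\section{Comparison Principle}\label{S:comparison}

\subsection{Convex Evolutions}
The following lemma is a version of Alexandrov's comparison principle.

\begin{lemma}\label{L:contraction}
If $K$ and $K'$ are convex evolutions with swept areas $\pi$ and $\pi'$, then
\[
|K(t)\setminus K'(t)|\le|K(0)\setminus K'(0)|+(\pi'-\pi)^+\big(S^1\times(0,t)\big).
\]
\end{lemma}

\begin{proof}
Put $k_\emptyset=+\infty$ and $\Omega=\{(e,s)\mid0<s<t,\ k_{K(s)}(e)<k_{K'(s)}(e)\}$. Let $S$ and $S'$ be the preimages of $\Omega$ under $(\widehat{DT},T)$ and $(\widehat{DT'},T')$. We ignore null sets.

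If $x\in S$, then $\langle x,\widehat{DT}\rangle=k_{K(T)}(\widehat{DT})<k_{K'(T)}(\widehat{DT})$, so $x\notin K'(T(x))$. Consequently, every $x\in K'(0)$ that belongs to $S$ or to $K(t)\setminus K'(t)$ satisfies $T'(x)<\min\{T(x),t\}$ and is interior to $K(T'(x))$. Such an $x$ satisfies
\[
k_{K(T')}(\widehat{DT'})<\langle x,\widehat{DT'}\rangle=k_{K'(T')}(\widehat{DT'}),
\]
and so belongs to $S'$. As $S$ and $K(t)$ are disjoint, we conclude that
\[
\pi(\Omega)+|K(t)\setminus K'(t)|\le\pi'(\Omega)+|K(0)\setminus K'(0)|.\qedhere
\]
\end{proof}

Let $A\in L^1(S^1)$ be even, nonnegative, and nonzero. By the solution of the even logarithmic Minkowski problem \cite{BLYZ}, there is a symmetric convex body $W$ whose support function $h$ satisfies $h(h+h'')=A$. This measure has no atoms, so $W$ is strictly convex. The sets
\begin{equation}\label{E:shrinker}
y+\sqrt{R^2-2t}\;W,\qquad0\le t<R^2/2,
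\end{equation}
form a convex evolution with swept area $A\,d\theta\,dt$.

\subsection{Self-Similar Barriers Determine the Flow}
Consider a sequence of equations, each of which is either \eqref{E:main}, for some medium and some $\ep$, or \eqref{E:effective} with a smooth, even, positive coefficient. Let $W$ be a symmetric, strictly convex body.

We call the sequence \emph{$W$-consistent} if the following holds for a dense set of pairs $(y,R)$. The $n$th equation has a nonincreasing family of Jordan domains, bounded by a smooth solution for $t>0$, and these converge to \eqref{E:shrinker} for each $t<R^2/2$.

\begin{prop}\label{P:barriers}
The solutions $u_n$ of a $W$-consistent sequence with initial datum $u_0\in UC(\R^2)$ converge locally uniformly. The limit depends only on $W$ and $u_0$.
\end{prop}

\begin{proof}
Two $W$-consistent sequences can be interlaced, so the second claim follows from the first. Let $u^*$ and $u_*$ be the half-relaxed limits. Given $c_1<c_2$, set $E=\{u^*\ge c_2\}$ and $F=\{u_*\le c_1\}$. It suffices to show that $E\cap F=\emptyset$.

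\textbf{Step 1: Avoidance.}
By a \emph{barrier} we mean a time translate of \eqref{E:shrinker}, or the closure of its complement. Both $E$ and $F$ have the following property:
\begin{quote}
If the set misses a barrier on the parabolic boundary of a compact cylinder, then it misses the barrier in the whole cylinder.
\end{quote}
To see this, enlarge the barrier slightly, approximate it by smooth solutions, and compare these with $u_n$. Recall that the indicator function of a smooth flow is a viscosity solution \cite{BSS}. The property passes to translates and to Kuratowski upper limits.

The same barriers show that $u^*$ and $u_*$ are finite and equal $u_0$ at time zero. So $\dist(E(0),F(0))\ge d_0$ for some $d_0>0$. They also give
\begin{equation}\label{E:holder}
E(t+s)\subseteq E(t)+B_{C\sqrt s},\qquad F(t+s)\subseteq F(t)+B_{C\sqrt s}.
\end{equation}
Choose $\tau_0=cd_0^2$ so that $\dist(E(s),F(s'))\ge3d_0/4$ for $s,s'\in[0,\tau_0]$. We will show that $\dist(E(t),F(t))\ge d_0$ for $t<\tau_0$. Iterating in time then proves the proposition.

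\textbf{Step 2: Regularization.}
Suppose the claim fails. For small $\iota>0$, the infimum of
\[
|y-y'|+\frac{(s-t)^2+(s'-t)^2}\tau+\frac\iota{\tau_0-t}
\]
over $y\in E(s)$, $y'\in F(s')$, $s,s'\in[0,\tau_0]$, and $t\in[0,\tau_0)$ is less than $d_0$, uniformly in $\tau>0$. We may assume that it is attained, after replacing $E$ and $F$ by upper limits of their translates along a minimizing sequence. For small $\tau$, \eqref{E:holder} shows that the optimal times lie in $(0,\tau_0)$, away from the endpoints.

Let $t_0$ be the optimal $t$, and let $x_0$ be the midpoint of $y$ and $y'$. Define
\[
d_E(x,t)=\min\{|x-y|+(s-t)^2/\tau\mid s\in[0,\tau_0],\ y\in E(s)\},
\]
and define $d_F$ likewise. The point $x_0$ is at distance at least $d_0/4$ from every $E(s)$ and $F(s)$ with $s\in[0,\tau_0]$. So $d_E$ and $d_F$ are semiconcave near $(x_0,t_0)$.

The function $d_E+d_F+\iota/(\tau_0-t)$ has a minimum at $(x_0,t_0)$. Hence $d_E$ and $d_F$ are strictly differentiable there, and
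\[
Dd_E=-Dd_F=:n\in S^1,\qquad\partial_td_E+\partial_td_F<0.
\]

Let $b$ minimize $\langle\cdot,n\rangle$ on $W$, and use the coordinates $x=x_0+x_1n^\perp-x_2b$. Near $(x_0,t_0)$, the sublevel sets of $d_E$ and $d_F$ through this point have the form $\{x_2\le f(x_1,t)\}$ and $\{x_2\ge g(x_1,t)\}$. They are unions of translates of $E$ and $F$, so they have the avoidance property.

The functions $f$ and $g$ are strictly differentiable at $(0,t_0)$. At that point, $f=g=0$, $f_{x_1}=g_{x_1}=0$, and $f_t>g_t$. Moreover, $f(\cdot,t_0)\le g(\cdot,t_0)$. Exchanging $E$ and $F$ if necessary, we may assume that $f_t>0$. Choose $R_1$ and $R_2$ with
\[
\max\{g_t,0\}<1/R_1<1/R_2<f_t.
\]

\textbf{Step 3: Two arcs.}
Near its lowest point, a translate of $RW$ is the epigraph of a function $\text{const}+R\chi((x_1-y_1)/R)$. Here $\chi\ge0$ is Lipschitz and strictly convex, and $\chi(0)=0$. Under \eqref{E:shrinker}, this graph rises with speed $R^{-1}+O(|x_1-y_1|)$.

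Fix a small $\varepsilon_0>0$ and take $r\ll\varepsilon_0$. As $y_1$ ranges over $[-\varepsilon_0,\varepsilon_0]$, the slope of the chord of this graph over $[-r,r]$ covers a neighborhood of zero independent of $r$. So we can find such graphs $l_1$ and $l_2$, with radii $R_1$ and $R_2$, that agree with $f(\cdot,t_0)$ at $x_1=\pm r$.

We claim that $f(\cdot,t_0)\le l_2$ on $[-r,r]$. Otherwise, a vertical translate of $l_2$ touches $f(\cdot,t_0)$ from above, and lies strictly above it at $\pm r$. The barrier through this translate rises more slowly than $f$. It therefore lies strictly above $f$ at slightly earlier times, which contradicts avoidance. The same argument, with the complement of \eqref{E:shrinker} as the barrier, gives $g(\cdot,t_0)\ge l_1$.

Finally, $l_i'=\chi'((x_1-y_{1,i})/R_i)$, the function $\chi'$ is strictly increasing, and $R_2<R_1$. So $l_2-l_1$ first decreases strictly and then increases strictly. It vanishes at $\pm r$, and hence is negative in between. We conclude that $0=f(0,t_0)\le l_2(0)<l_1(0)\le g(0,t_0)=0$, a contradiction.
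\end{proof}

\subsection{Proofs of Proposition \ref{P:effective} and Theorem \ref{T:main}}

\begin{proof}[Proof of Proposition \ref{P:effective}]
Under $V=A_n\kappa$, a smooth, uniformly convex curve remains so until it shrinks to a point \cite{Ga}. Its swept area is $A_n\,d\theta\,dt$ up to that time.

If $A\ne0$, start from such curves converging to the boundary of $y+RW$. Lemma \ref{L:contraction} shows that the sequence of equations is $W$-consistent, and Proposition \ref{P:barriers} applies. If $A=0$, then discs are stationary in the limit, and comparison with them gives convergence to $u_0$. Continuity in $A$ follows by a diagonal argument.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose the theorem fails. Then there are $\eta>0$ and media $(a_n,m_n)$, not necessarily distinct, such that $a_n\le\Lambda m_n$,
\[
\mathfrak d_n:=\int_{\cE_n}\bar A_n\to0,\qquad\text{and}\qquad\limsup_{\ep\to0^+}\sup_{\mathcal Q}|u^{n,\ep}-\bar u_n|>\eta.
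\]
Choose smooth, even, positive $A_n$ with $\|A_n-\bar A_n\|_{L^1}\to0$, whose solutions $v_n$ satisfy $\sup_{\mathcal Q}|v_n-\bar u_n|\to0$.

Assume first that $\int\bar A_n\ge c>0$, and let $W_n$ be a body associated with $\bar A_n$. Its area $\frac12\int\bar A_n$ is bounded above and below. If $W_n$ has diameter $L$, then the middle half of its boundary has normals within $CL^{-2}$ of one axis and subtends a fixed fraction of its area. Since $\bar A_n\le\Lambda$, the diameter is bounded. So, along a subsequence, $W_n\to W$, where $W$ is a symmetric convex body with $h(h+h'')\le\Lambda$. In particular, $W$ is strictly convex.

Apply Theorem \ref{T:convex} to the $n$th medium with $K_0=y+RW_n$. By Lemma \ref{L:contraction}, every subsequential limit $K(t)$ contains $y+\sqrt{R^2-2t}\,W_n$, and exceeds it in area by at most $t\mathfrak d_n$.

By a diagonal argument, we can therefore choose $\ep_n\to0^+$ with $\sup_{\mathcal Q}|u^{n,\ep_n}-\bar u_n|>\eta$, so small that the equations for $u^{n,\ep_n}$ are $W$-consistent. By Lemma \ref{L:contraction}, the equations for $v_n$ are $W$-consistent as well. Proposition \ref{P:barriers} shows that $u^{n,\ep_n}$ and $v_n$ have the same limit, which is a contradiction.

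If instead $\int\bar A_n\to0$ along a subsequence, we apply Theorem \ref{T:convex} to discs. These are stationary in the limit, so both $u^{n,\ep_n}$ and $v_n$ converge to $u_0$. This is again a contradiction.
\end{proof}

\begin{remark}
Theorem \ref{T:main} would give homogenization in every smooth planar medium if, for $\sigma$-almost every irrational $e$, the condition $|\nabla U_e|^{-1}\in L^1$ implied $|\nabla U_e|^{-1}\in L^3$. We know neither a proof of this implication nor a counterexample.
\end{remark}

\end{document}
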